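# Conformal dimension is monotone under large scale conformal maps and coarse embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pansu proved that a large scale conformal map $G\to G'$ between hyperbolic groups forces the critical exponent for the $\ell^p$-cohomology of $G$ to be at most the conformal dimension of $\partial G'$. We prove the sharp inequality that he expected, $\operatorname{Confdim}\partial G\le\operatorname{Confdim}\partial G'$. It also holds for coarse embeddings and regular maps, and hence for all hyperbolic subgroups of hyperbolic groups. We also determine the critical exponent of the Poincaré profiles of the hyperbolic cone over any compact Ahlfors regular space. This answers questions of Hume–Mackay–Tessera and Hume–Mackay.

## 1. Introduction

A *group* will mean a finitely generated group with a word metric, or a connected Lie group with a left-invariant Riemannian metric. If $G$ has polynomial growth, let $d(G)$ be its degree of growth. This covers nilpotent groups and elementary hyperbolic groups. If $G$ is non-elementary hyperbolic, let $d(G)=\operatorname{Confdim}\partial G$. Here $\operatorname{Confdim}Z$ is the infimum of the $s$ such that $Z$ is quasisymmetric to an Ahlfors $s$-regular space.

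### Previous results

Building on work of Benjamini and Schramm [BS], Pansu [P, Theorem 1] proved that a large scale conformal map $G\to G'$ between nilpotent or hyperbolic groups forces $d_1(G)\le d(G')$. For nilpotent groups $d_1=d$. For hyperbolic groups $d_1(G)=\operatorname{CohDim}(G)$, the infimum of the $p$ for which the first $\ell^p$-cohomology is nonzero. This can be strictly smaller than the conformal dimension [BP]. Pansu writes that one expects it to be replaced by the conformal dimension [P, §1.6].

A second line of work concerns *regular maps* between bounded degree graphs, that is, Lipschitz maps whose fibres have bounded cardinality. They include coarse embeddings and inclusions of finitely generated subgroups. The Poincaré profiles $\Lambda^p_X$ of Hume, Mackay and Tessera [HMT1] are monotone under regular maps. Hence so is
$$p_\Lambda(X)=\inf\{p\ge1:\Lambda^p_X(r)=O(r^{1-1/p})\}.$$
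The hyperbolic cone over a compact Ahlfors regular space $Z$ satisfies $p_\Lambda(\operatorname{Con}Z)\le\max\{1,\operatorname{Confdim}Z\}$ [HMT2, Theorem 5.16].

The best lower bounds known to me are those of Hume and Mackay [HM], which extend [HMT1, HMT2]. They give equality for hyperbolic groups whose boundary attains its conformal dimension, for $Z=Z'\times[0,1]$, and for Heintze groups $\mathbb R^n\rtimes_A\mathbb R$ with $A$ diagonalisable. They also show that a torsion-free hyperbolic group of conformal dimension $>1$ has $p_\Lambda>1$; see also [BGT]. Two questions remained open:

- whether equality always holds ([HMT2, Question 8.6], [HM, Question 1.4]);
- whether conformal dimension is monotone under regular maps between hyperbolic groups ([HM, Question 1.5]).

### New results

Pansu's classes of maps are recalled in §2.2.

**Theorem A.** *Let $G$ and $G'$ be groups, each hyperbolic or of polynomial growth, and suppose that $G$ does not have linear growth. If there is a large scale conformal, uniformly conformal or regular map $G\to G'$, then*
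$$d(G)\le d(G').$$
*If $G'$ is finitely generated, a coarsely conformal map suffices.*

The same invariant now appears on both sides, so the identity map gives equality. If $G$ has linear growth, the inequality is automatic unless $d(G')=0$, and $\mathbb Z\subset F_2$ shows that this case must be excluded.

In particular, if $H$ is a non-elementary hyperbolic subgroup of a finitely generated hyperbolic group $G$, then $\operatorname{Confdim}\partial H\le\operatorname{Confdim}\partial G$, whether or not $H$ is quasiconvex.

**Theorem B.** *Let $Z$ be a compact Ahlfors regular space and let $1<p<\infty$. Then*
$$\Lambda^p_{\operatorname{Con}Z}(r)=O(r^{1-1/p})\iff p>\operatorname{Confdim}Z .$$
*Moreover $p_\Lambda(\operatorname{Con}Z)=\max\{1,\operatorname{Confdim}Z\}$. In particular $p_\Lambda(G)=\max\{1,\operatorname{Confdim}\partial G\}$ for every non-elementary hyperbolic group $G$.*

**Theorem C.** *Let $G$ be a non-elementary hyperbolic group.*

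1. *If $G$ has a coarsely conformal map to an Ahlfors $Q$-regular space, $Q\ge1$, then $\operatorname{Confdim}\partial G<Q$.*
2. *If a bounded degree graph quasi-isometric to $G$ is the contact graph of a packing of balls in $\mathbb R^n$, then $\operatorname{Confdim}\partial G<n$.*

The corresponding obstructions in [P, §7] and [BS] are cohomological and bound $\operatorname{CohDim}(G)$.

### Method

Vanishing of $\ell^p$-cohomology says that functions of finite $p$-energy are constant on the whole boundary. We ask only for one measure with small atoms on which all functions of energy at most $1$ are nearly constant. We call this *$p$-concentration*. The main step (§4) shows that $\operatorname{Con}Z$ is $p$-concentrated for $1\le p\le\operatorname{Confdim}Z$.

The proof uses the description of conformal dimension by combinatorial modulus, due to Keith–Kleiner and Carrasco Piaggio [C]. Bourdon and Kleiner [BK2] used that description to decide when continuous functions of finite energy separate boundary points. The upper bounds in §5 adapt the test function arguments of [P] and [HMT2]. The passage from arbitrary measures to counting measures in §6 is an $\ell^p$ analogue of a theorem of Dvořák and Norin on separators [DN].

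## 2. Preliminaries

### 2.1. Graphs and groups

Distances are written $|x-y|$. Balls are closed, and $\ell B$ is the ball concentric with $B$ with $\ell$ times the radius. Graphs are connected, have bounded degree, and are identified with their vertex sets.

For a function $u$ on a graph and an edge $e=xy$, put $\nabla u(e)=|u(x)-u(y)|$. Write $\|\nabla u\|_p$ for the $\ell^p$ norm over all edges, and $\|\nabla u\|_{p,A}$ for the norm over edges with both ends in $A$.

For a group $G$, let $X_G\subset G$ be a maximal set with mutual distances at least $1$, and join distinct points at distance at most $3$. This graph is quasi-isometric to $G$. A regular map between groups means a regular map $X_G\to X_{G'}$.

A group of polynomial growth is unimodular, $d(G)$ is an integer, and $\operatorname{vol}B(r)\asymp r^{d(G)}$ for $r\ge1/2$ [Gr, Gu].

### 2.2. Maps

Following [P], a map $f$ between metric spaces is *$(R,S,R',S')$-coarsely conformal* if one can assign to each ball $B$ of radius in $[R,S]$ a ball $B'\supset f(B)$ of radius in $[R',S']$ with the following property. For every $\ell'\ge1$ there are $\ell\geq 1$ and $N'$ such that, whenever the balls $\ell B_j$ are pairwise disjoint, the family $(\ell'B_j')$ splits into $N'$ pairwise disjoint families. The map is:

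- *coarsely conformal* if, for some $R>0$, it is $(R,S,0,\infty)$-coarsely conformal for all finite $S\ge R$;
- *uniformly conformal* if, for every $R'>0$, there is $R>0$ such that it is $(R,S,R',\infty)$-coarsely conformal for all finite $S\ge R$;
- *large scale conformal* if, for every $R'>0$, there is $R>0$ such that it is $(R,\infty,R',\infty)$-coarsely conformal.

Each condition implies the previous one.

Let $X$ be a graph and let $Y$ be a group or a graph. Call $f:X\to Y$ *ball-regular* if there are balls $B_e\subset Y$, indexed by the edges of $X$, such that $B_e$ contains the images of both ends of $e$, and every unit ball meets $B_e$ for a uniformly bounded number of edges $e$. The same then holds for balls of any fixed radius, since they are covered by boundedly many unit balls.

**Lemma 2.1.** (a) *Let $f:G\to Y$ be a coarsely conformal map from a group to a metric space. There are balls $B_e$, each containing the images of the ends of the edge $e$ of $X_G$, such that the family $(3B_e)$ has bounded multiplicity.*

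(b) *Under any of the hypotheses of Theorem A there is a ball-regular map $X_G\to G'$.*

*Proof.* (a) Take $S=\max\{R,3\}$ and $\ell'=3$. Let $\beta_e$ be the ball of radius $S$ about an end of $e$, and put $B_e=\beta'_e$. Each $\ell\beta_e$ meets boundedly many others. So the edges split into boundedly many classes, within each of which the $\ell\beta_e$ are disjoint. In each class the balls $3B_e$ have multiplicity at most $N'$.

(b) If $f$ is uniformly conformal, we can take the radii of the $B_e$ in (a) to be at least $1$. Then $y\in 3B_e$ whenever $B_e$ meets $B(y,1)$. If $G'$ is finitely generated, (a) suffices because unit balls have bounded cardinality. For a regular map, take balls $B_e$ of a fixed large radius. ∎

### 2.3. Cones and modulus

Let $Z$ be a compact Ahlfors $s$-regular space, $s>0$, scaled so that $0<\operatorname{diam}Z<1$. Put $r_n=2^{-n}$ and choose maximal $r_n$-separated sets $Z_0\subset Z_1\subset\cdots$.

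The vertices of $\operatorname{Con}Z$ are the pairs $v=(z_v,n)$ with $z_v\in Z_n$. We call $n$ the *level* of $v$ and put $r(v)=r_n$. Distinct vertices $v,w$ are adjacent if their levels differ by at most $1$ and
$$|z_v-z_w|\le32\,(r(v)+r(w)).$$
For $z\in Z$, let $\pi_n(z)$ be a level $n$ vertex $v$ minimising $|z-z_v|$. Then $|z-z_v|\le r_n$, and $\pi_n(z)$ is adjacent to $\pi_{n+1}(z)$. Ahlfors regularity gives
$$\#\bigl(Z_n\cap B(z,t)\bigr)\le C(1+t/r_n)^s. \tag{1}$$

We use the following standard facts ([BoS], [BP]; see also [BK2, §2]). The graph $\operatorname{Con}Z$ is hyperbolic, and its quasi-isometry class depends only on the quasisymmetry class of $Z$. If $G$ is a non-elementary hyperbolic group, then $\partial G$ is quasisymmetric to an Ahlfors regular space $Z$, and $G$ is quasi-isometric to $\operatorname{Con}Z$ for every such $Z$.

A *level $n$ path* is a simple path all of whose vertices have level $n$. Its steps have length at most $64r_n$ in $Z$. A function $\rho\ge0$ on the level $n$ vertices is *admissible* for a family $\Gamma$ of such paths if $\sum_{v\in\gamma}\rho(v)\ge1$ for all $\gamma\in\Gamma$. For $q>0$, let $\operatorname{Mod}_q\Gamma$ be the minimum of $\sum\rho^q$ over admissible $\rho$.

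For $z\in Z$ and $n\ge m\ge0$, let $\Gamma(z,m,n)$ be the family of level $n$ paths containing a vertex $v$ with $|z_v-z|\le r_m$ and a vertex $w$ with $|z_w-z|\ge2r_m$. Put
$$M_q(k)=\sup_{z,m}\operatorname{Mod}_q\Gamma(z,m,m+k).$$
This is finite by (1), since the indicator of $\{|z_v-z|\le r_m\}$ is admissible.

**Theorem 2.2** (Keith–Kleiner, Carrasco Piaggio [C]; see also [M, Theorem 1.2]). *If $q>0$ and $M_q(k)\to0$ as $k\to\infty$, then $\operatorname{Confdim}Z\le q$.*

The cited theorem says that $\operatorname{Confdim}Z=\inf\{q>0:\liminf_kM_q(k)=0\}$, where the centres $z$ lie in $Z_m$ and adjacency means that dilated balls intersect. Our path families contain those, so the stated implication follows.

If $s<1$, then $\Gamma(z,m,m+k)$ is empty for all large $k$, uniformly in $z$ and $m$. Indeed, a path in it would have at least $c2^k$ vertices over $B(z,2r_m)$, contrary to (1). So Theorem 2.2 includes the well-known fact
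$$\operatorname{Confdim}Z\in\{0\}\cup[1,\infty). \tag{2}$$

## 3. Concentration

The letters $\mu,\nu$ denote finitely supported probability measures. Put
$$D_\mu(u)=\iint|u(x)-u(y)|\,d\mu(x)\,d\mu(y).$$
For every constant $c$,
$$\int\Bigl|u-\int u\,d\mu\Bigr|\,d\mu\le D_\mu(u)\le2\int|u-c|\,d\mu. \tag{3}$$

**Definition.** Let $1\le p<\infty$. A graph $X$ is *$p$-concentrated* if for every $\varepsilon>0$ there is a measure $\mu$ on $X$, with all atoms at most $\varepsilon$, such that
$$D_\mu(u)\le\varepsilon\|\nabla u\|_p\quad\text{for all }u:X\to\mathbb R.$$

Finite graphs are never $p$-concentrated. A $p$-concentrated graph is $p'$-concentrated for $1\le p'\le p$.

If $f:X\to X'$ is regular, then $\|\nabla(u\circ f)\|_p\le C\|\nabla u\|_p$, and pushing a measure forward multiplies its largest atom by at most a constant. So $p$-concentration passes from $X$ to $X'$. In particular it is a quasi-isometry invariant.

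**Proposition 3.1.** *If $G$ has polynomial growth and $1\le p<d(G)$, then $X_G$ is $p$-concentrated.*

*Proof.* This is the usual Poincaré inequality on groups. Let $\pi:G\to X_G$ be a Borel map moving points by at most $1$, and put $\tilde u=u\circ\pi$. Let $B(r)$ be the ball about the identity.

The fibres of $\pi$ have bounded volume. For $h\in B(1)$, the vertices $\pi(g)$ and $\pi(gh)$ are equal or adjacent. Hence $\|\tilde u(\cdot\,h)-\tilde u\|_{L^p(G)}\le C\|\nabla u\|_p$. By right invariance of the volume, for $r\in\mathbb N$ and $h\in B(2r)$,
$$\|\tilde u(\cdot\,h)-\tilde u\|_{L^p(G)}\le2Cr\|\nabla u\|_p .$$
Let $\mu_r$ be the image under $\pi$ of the normalised volume on $B(r)$. Its largest atom tends to $0$, and
$$D_{\mu_r}(u)^p\le\frac{\operatorname{vol}B(2r)}{(\operatorname{vol}B(r))^2}(2Cr)^p\|\nabla u\|_p^p\le C'r^{p-d(G)}\|\nabla u\|_p^p.\qquad∎$$

## 4. Cones are concentrated up to the conformal dimension

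**Theorem 4.1.** *If $1\le p\le\operatorname{Confdim}Z$, then $\operatorname{Con}Z$ is $p$-concentrated.*

This follows from Lemmas 4.2 and 4.3 below.

Define $\Gamma'(z,m,n)$ like $\Gamma(z,m,n)$, with the radii $r_m$ and $2r_m$ replaced by $\frac54r_m$ and $\frac74r_m$. If $n\ge m+7$, steps have length at most $r_m/2$. So every path in either family has a subpath in the same family lying over $B(z,3r_m)$. This gives:

> **Localisation.** If $n\ge m+7$, an admissible function for $\Gamma(z,m,n)$ or $\Gamma'(z,m,n)$ remains admissible when it is set to zero outside $\{v:|z_v-z|\le3r_m\}$.

**Lemma 4.2.** *Let $p\ge1$. If $\operatorname{Con}Z$ is not $p$-concentrated, there are an integer $l\ge7$ and a constant $C_*$ such that*
$$\sum_{n\ge m+l}\operatorname{Mod}_p\Gamma'(z,m,n)\le C_*\quad\text{for all }z\in Z,\ m\ge0. \tag{4}$$

*Proof.* By hypothesis there is $\varepsilon\in(0,1)$ such that every $\mu$ with atoms at most $\varepsilon$ admits a function $u$ with
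$$\|\nabla u\|_p=1,\qquad D_\mu(u)>\varepsilon. \tag{5}$$
Choose $l\ge7$ such that
$$260\cdot2^{-l}\le\varepsilon,\qquad\sum_{i\ge l}(260\cdot2^{-i})^{1/p}\le\varepsilon/8.$$
Fix $z$ and $m$, and put $\Gamma=\bigcup_{n\ge m+l}\Gamma'(z,m,n)$. We may assume that $\Gamma$ is nonempty.

*Step 1: each path defines a measure on level $m+l$.* Let $\gamma\in\Gamma$ have level $n$. For $t\in[0,1]$, let $\gamma(t)$ be the first vertex $v$ of $\gamma$ such that
$$\Bigl|\,|z_v-z|-\bigl(\tfrac54+\tfrac t2\bigr)r_m\Bigr|\le64r_n .$$
Such a vertex exists because $\gamma$ crosses the annulus in steps of length at most $64r_n$. For $m+l\le j\le n$, put $\gamma_j(t)=\pi_j(z_{\gamma(t)})$. These are step functions of $t$, and $\gamma_n(t)=\gamma(t)$.

If $\gamma_j(t)=v$, then
$$\Bigl|\,|z_v-z|-\bigl(\tfrac54+\tfrac t2\bigr)r_m\Bigr|\le65r_j. \tag{6}$$
So for every vertex $v$,
$$\operatorname{Leb}\{t:\gamma_j(t)=v\}\le260\cdot2^{m-j}. \tag{7}$$
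For $j<n$, the vertices $\gamma_j(t)$ and $\gamma_{j+1}(t)$ span an edge. By (7), a given edge occurs for a set of $t$ of measure at most $260\cdot2^{m-j}$. Hence, for every function $u$,
$$\int_0^1|u(\gamma_j(t))-u(\gamma_{j+1}(t))|^p\,dt\le260\cdot2^{m-j}\|\nabla u\|_p^p .$$
Apply Hölder's inequality and sum over $m+l\le j<n$ to get
$$\int_0^1|u(\gamma_{m+l}(t))-u(\gamma(t))|\,dt\le\frac\varepsilon8\|\nabla u\|_p .$$

Let $\mu_\gamma$ be the image of Lebesgue measure under $\gamma_{m+l}$. Its atoms are at most $\varepsilon$, by (7). Since $|u(\gamma(t))-u(\gamma(t'))|\le\sum_{e\subset\gamma}\nabla u(e)$, we obtain
$$D_{\mu_\gamma}(u)\le\sum_{e\subset\gamma}\nabla u(e)+\frac\varepsilon4\|\nabla u\|_p. \tag{8}$$

*Step 2: boundedly many functions serve for all paths.* By (6) and the choice of $l$, every $\mu_\gamma$ is supported in
$$T=\{v\text{ of level }m+l:\ |z_v-z|\le2r_m\}.$$
By (1), $\#T\le C(1+2^{l+1})^s$. Each $v\in T$ is $l$ edges away from $\pi_m(z_v)$, and the vertices $\pi_m(z_v)$, $v\in T$, are pairwise equal or adjacent. So $T$ has diameter at most $2l+1$ in $\operatorname{Con}Z$. For probability measures $\mu,\mu'$ on $T$ it follows that
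$$|D_\mu(u)-D_{\mu'}(u)|\le2(2l+1)\,\|\mu-\mu'\|_{\ell^1}\,\|\nabla u\|_p. \tag{9}$$

Put $\eta=\varepsilon/(8(2l+1))$. Let $\mu_1,\dots,\mu_P$ be a maximal $\eta$-separated subset of $\{\mu_\gamma:\gamma\in\Gamma\}$ in $\ell^1(T)$. These measures lie in a simplex of bounded dimension, so $P\le P_0$ for a constant $P_0$ independent of $z$ and $m$. Choose $u_i$ satisfying (5) for $\mu_i$.

Given $\gamma\in\Gamma$, pick $i$ with $\|\mu_\gamma-\mu_i\|_{\ell^1}\le\eta$. Then (9) gives $D_{\mu_\gamma}(u_i)\ge3\varepsilon/4$, and (8) gives $\sum_{e\subset\gamma}\nabla u_i(e)\ge\varepsilon/2$. Therefore the function
$$\rho(v)=\frac2\varepsilon\max_{1\le i\le P}\ \max_{e\ni v}\nabla u_i(e),\qquad v\in\operatorname{Con}Z,$$
restricts on each level $n\ge m+l$ to an admissible function for $\Gamma'(z,m,n)$. Summing over all vertices of the cone gives $\sum\rho^p\le2P_0(2/\varepsilon)^p$. The levels are disjoint, so (4) follows. ∎

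The next lemma is a version of the submultiplicativity argument of [BK1] and [C] in which the intermediate level may depend on the annulus.

**Lemma 4.3.** *If (4) holds with $l\ge7$, then $\operatorname{Confdim}Z<p$.*

*Proof.* By (1), there is $L\ge1$ such that every ball of radius $3r_j$ contains at most $L$ points of $Z_j$, for every $j$. Put $\eta=1/(4L^p)$ and $K=l+\lceil C_*/\eta\rceil$.

By (4), for each $z$ and $m$ there is $j\in[m+l,m+K]$ with $\operatorname{Mod}_p\Gamma'(z,m,j)\le\eta$. By localisation and (1), there is an admissible $\rho$ for this family with $\sum\rho^p\le\eta$, supported on at most $N$ vertices, where $N$ is independent of $z$ and $m$. Fix $q\in(0,p)$ so close to $p$ that $N^{1-q/p}\eta^{q/p}\le2\eta$. Hölder's inequality gives $\sum\rho^q\le2\eta$.

Let $k\ge K+7$ and $n=m+k$, so that $n\ge j+7$. For each level $j$ vertex $v$, choose $\rho_v$ admissible for $\Gamma(z_v,j,n)$, supported over $B(z_v,3r_j)$, with $\sum\rho_v^q\le M_q(n-j)$. A level $n$ vertex $w$ lies in at most $L$ of these supports. Hence
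$$\tilde\rho(w):=L\max_v\rho(v)\rho_v(w)\ \ge\ \sum_v\rho(v)\rho_v(w).$$

We claim that $\tilde\rho$ is admissible for $\Gamma(z,m,n)$. Let $\gamma$ belong to this family. The projections $\pi_j(z_w)$ of consecutive vertices $w$ of $\gamma$ are equal or adjacent, since $2r_j+64r_n\le64r_j$. As $r_j\le r_m/4$, the set of these projections contains a path $\gamma'\in\Gamma'(z,m,j)$.

Let $v\in\gamma'$. Then $\gamma$ has a vertex $w$ with $|z_w-z_v|\le r_j$. Since $\gamma$ has diameter at least $r_m$ in $Z$, it also has a vertex $w'$ with $|z_{w'}-z_v|\ge r_m/2\ge2r_j$. Thus $\gamma\in\Gamma(z_v,j,n)$, and
$$\sum_{w\in\gamma}\tilde\rho(w)\ge\sum_{v\in\gamma'}\rho(v)\sum_{w\in\gamma}\rho_v(w)\ge1.$$
This proves the claim.

Now
$$\sum\tilde\rho^{\,q}\le L^q\sum_v\rho(v)^q\sum_w\rho_v(w)^q\le2\eta L^qM_q(n-j)\le\tfrac12M_q(n-j).$$
Taking the supremum over $z$ and $m$, we get
$$M_q(k)\le\tfrac12\max_{1\le i\le K}M_q(k-i)\qquad(k\ge K+7).$$
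All terms are finite, so $M_q(k)\to0$. By Theorem 2.2, $\operatorname{Confdim}Z\le q<p$. ∎

## 5. Obstructions to concentration

In this section we may assume that $X$ is infinite. A *bump* on a metric space $W$ is a function
$$\phi(x)=\min\bigl\{1,(2-|x-o|/t)_+\bigr\},$$
where $B(o,t)$ contains at least two points. It is $1/t$-Lipschitz, equals $1$ on $B(o,t)$, and vanishes outside $B(o,2t)$.

**Lemma 5.1.** *Let $W$ be a doubling metric space and let $F:X\to W$ have fibres of bounded cardinality. If $\|\nabla(\phi\circ F)\|_p$ is bounded over all bumps $\phi$, then $X$ is not $p$-concentrated.*

*Proof.* Suppose every ball in $W$ is covered by $L$ balls of a quarter of its radius, and put $c=1/(2L)$. If the atoms of $\mu$ are small enough, those of $\nu=F_*\mu$ are less than $c$.

Let $t_0$ be the infimum of the radii of balls of $\nu$-measure at least $c$. Since $\nu$ is finitely supported, $0<t_0<\infty$. Choose a ball $B(o,t)$ of measure at least $c$ with $t<2t_0$. It contains at least two points.

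The ball $B(o,2t)$ is covered by $L$ balls of radius $t/2<t_0$, so its measure is at most $1/2$. The corresponding bump satisfies $D_\mu(\phi\circ F)=D_\nu(\phi)\ge c$. As $\|\nabla(\phi\circ F)\|_p$ is bounded, the definition of $p$-concentration fails for small $\varepsilon$. ∎

### 5.1. Hyperbolic targets

Give the vertices of $\operatorname{Con}Z$ the auxiliary metric
$$\delta(v,w)=|z_v-z_w|+|r(v)-r(w)|.$$
It is doubling, being the metric of a subset of $Z\times[0,1]$. Distinct vertices satisfy $\delta(v,w)\ge r(v)/2$.

**Lemma 5.2.** *If $\sigma$ is a geodesic of the graph $\operatorname{Con}Z$ from $a$ to $b$, then $\delta(a,b)\le C\max_{v\in\sigma}r(v)$ for an absolute constant $C$.*

*Proof.* Let $n_a,n_b$ be the levels of $a,b$, and let $j$ be the least level on $\sigma$. Let $i$ be the largest integer in $[0,j]$ with $|z_a-z_b|\le r_i$. Then $\pi_i(z_a)$ and $\pi_i(z_b)$ are equal or adjacent, so $\sigma$ has at most $n_a+n_b-2i+2$ vertices.

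The sum of $r(v)$ over the first $n_a-j$ vertices is at most $r_j$, and likewise over the last $n_b-j$. At most $2(j-i)+2$ vertices remain. Hence
$$|z_a-z_b|\le64\sum_{v\in\sigma}r(v)\le64\,(2(j-i)+4)\,r_j .$$
If $i<j$, then also $|z_a-z_b|>2^{j-i-1}r_j$. So $j-i$ is bounded by an absolute constant. Finally, $|r(a)-r(b)|\le r_j$. ∎

**Proposition 5.3.** *Let $Y$ be a group or graph quasi-isometric to $\operatorname{Con}Z$, and let $f:X\to Y$ be ball-regular. If $p\ge1$ and $p>\operatorname{Confdim}Z$, then $X$ is not $p$-concentrated.*

*Proof.* After a quasisymmetric change, we may assume that $Z$ is Ahlfors $s$-regular with $s<p$. Let $\Phi:Y\to\operatorname{Con}Z$ be a quasi-isometry and put $F=\Phi\circ f$. For each edge $e=xy$ of $X$, choose a geodesic $\sigma_e$ from $F(x)$ to $F(y)$.

Geodesics in $Y$ from the centre of $B_e$ to $f(x)$ and to $f(y)$ lie in $B_e$. By the Morse lemma and thinness of triangles, $\sigma_e$ lies in a uniform neighbourhood of $\Phi(B_e)$. Ball-regularity therefore gives $N$ such that each vertex of the cone lies on $\sigma_e$ for at most $N$ edges $e$. In particular, the fibres of $F$ have at most $2N$ points.

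Let $\phi$ be a bump for the metric $\delta$, with parameters $o$ and $t$, and put $U=B_\delta(o,2t)$. Since $B_\delta(o,t)$ contains two points, $r(o)\le2t$. Hence $r(v)\le4t$ on $U$.

Suppose the ends of $e$ map to $a$ and $b$, with $\phi(a)>\phi(b)$. Then $a\in U$. Follow $\sigma_e$ from $a$ and let $b'$ be its first vertex outside $U$, or $b'=b$ if there is none. Then $\phi(b')\le\phi(b)$. The function $r$ changes by a factor of at most $2$ along an edge, so Lemma 5.2 gives
$$\phi(a)-\phi(b)\le\frac{\delta(a,b')}t\le2C\max_{v\in\sigma_e\cap U}\frac{r(v)}t .$$
Summing over $e$ and using (1),
$$\|\nabla(\phi\circ F)\|_p^p\le N(2C)^p\sum_{v\in U}\Bigl(\frac{r(v)}t\Bigr)^p\le C'\sum_{n:\ r_n\le4t}\Bigl(\frac{r_n}t\Bigr)^{p-s}\le C''.$$
The constant does not depend on the bump, so Lemma 5.1 applies. ∎

### 5.2. Ahlfors regular targets

**Proposition 5.4.** *Let $Q\ge1$. The graph $X$ is not $Q$-concentrated in each of the following cases.*

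(a) *$X=X_G$, and $G$ has a coarsely conformal map to an Ahlfors $Q$-regular space $Y$.*

(b) *$X$ has a ball-regular map to a group $Y$ of polynomial growth of degree $Q$.*

(c) *$X$ is the contact graph of a packing of balls in $Y=\mathbb R^Q$.*

*Proof.* We first define $F:X\to W\subset Y$.

In (a), take $W=Y$, let $F$ be the given map, and take the balls $B_e$ from Lemma 2.1.

In (b), take $W=X_Y$ with the metric induced from $Y$. Let $F$ be the given map followed by a nearest point projection to $W$. Increase the radius of each $B_e$ by $1$. These balls have bounded multiplicity and contain the $F$-images of the ends of $e$.

In (c), take $W=Y$ and let $F$ send each vertex to the centre of its ball.

In every case $W$ is doubling and $F$ has fibres of bounded cardinality. Let $\phi$ be a bump on $W$ with parameters $o$ and $t$. In (b) we have $t\ge1$. Let $E$ be the set of edges $e=xy$ with $F(x)\in B(o,2t)$ and $F(x)\ne F(y)$, and put $\tau_e=\min\{t,|F(x)-F(y)|\}$. In (b) we have $\tau_e\ge1$. Then
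$$\|\nabla(\phi\circ F)\|_Q^Q\le t^{-Q}\sum_{e\in E}\tau_e^Q .$$
It suffices to find balls $A_e\subset B_Y(o,4t)$ of radius $\tau_e/2$, for $e\in E$, whose multiplicity is almost everywhere bounded independently of the bump. Comparing volumes then gives $\sum\tau_e^Q\le Ct^Q$, and Lemma 5.1 applies.

In (a), $B_e$ has radius at least $\tau_e/2$. So we can take $A_e=B(F(x),\tau_e/2)\subset3B_e$.

In (b), $B_e$ again has radius at least $\tau_e/2$. Moving from $F(x)$ along a geodesic towards its centre, we find a ball $A_e\subset B_e$ of radius $\tau_e/2$ containing $F(x)$.

In (c), if the packing ball of $x$ has radius at least $\tau_e/2$, take $A_e=B(F(x),\tau_e/2)$. Otherwise the packing ball of $y$ has radius at least $\tau_e/2$. Take $A_e$ inside it and containing the point of tangency, which is within $\tau_e/2$ of $F(x)$. The multiplicity of the $A_e$ is almost everywhere at most the maximal degree of $X$. ∎

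### 5.3. Proofs of Theorems A and C

*Proof of Theorem A.* By Lemma 2.1 there is a ball-regular map $X_G\to G'$. Suppose $d(G)>d(G')$. Then $G$ is unbounded, so $X_G$ has infinitely many edges. By ball-regularity, $G'$ is unbounded too.

If $G$ is non-elementary hyperbolic, put $p=d(G)$. Then $p\ge1$ by (2), and $X_G$ is $p$-concentrated by Theorem 4.1. If $G$ has polynomial growth, then $d(G)\ge2$, and we choose $p$ with $\max\{1,d(G')\}<p<d(G)$. Then $X_G$ is $p$-concentrated by Proposition 3.1.

In both cases $p\ge1$ and $p>d(G')$. If $G'$ is non-elementary hyperbolic, this contradicts Proposition 5.3. Otherwise $1\le d(G')<p$, so $X_G$ is $d(G')$-concentrated. This contradicts Proposition 5.4(b). ∎

*Proof of Theorem C.* If $\operatorname{Confdim}\partial G\ge Q\ge1$, then every graph quasi-isometric to $G$ is $Q$-concentrated, by Theorem 4.1. Apply Proposition 5.4(a) and (c). ∎

## 6. Poincaré profiles

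For a finite set $A\subset X$ with $|A|\ge2$, put
$$h^p(A)=\min\Bigl\{\frac{\|\nabla f\|_{p,A}}{\|f\|_p}:\ f:A\to\mathbb R,\ \sum_Af=0,\ f\ne0\Bigr\}.$$
The Poincaré profile [HMT1, HM] is
$$\Lambda_X^p(r)=\sup\{|A|\,h^p(A):2\le|A|\le r\}.$$
Allowing non-induced subgraphs would not change the supremum, since adding edges can only increase $h^p$. The estimate $\Lambda_X^p(r)=O(r^{1-1/p})$ is equivalent to
$$C_0:=\sup_A|A|\,h^p(A)^p<\infty. \tag{$*_p$}$$

**Theorem 6.1.** *For $1<p<\infty$, a graph $X$ is $p$-concentrated if and only if $(*_p)$ fails.*

**Lemma 6.2.** *Assume $(*_p)$. There are $\kappa,C_1>0$ such that every finite $B\subset X$ with $|B|\ge2$ carries a function $g:B\to[0,1]$ with*
$$\|\nabla g\|_{p,B}\le C_1,\qquad|\{g=0\}|\ge\kappa|B|,\qquad|\{g=1\}|\ge\kappa|B|.$$

*Proof.* Put $C_2=4^p(2^pC_0+2)$. We first show that every finite $A$ with $|A|\ge2$ carries a function $\phi:A\to[0,1]$ with $\{\phi=1\}\neq\emptyset$ and
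$$|\{\phi>0\}|\le\tfrac12|A|,\qquad|A|\,\|\nabla\phi\|_{p,A}^p+|\{\phi>0\}|\le C_2|\{\phi=1\}|. \tag{10}$$

Let $f$ attain $h^p(A)$ and let $a$ be a median of $f$. Since $f$ has mean zero, $\|f\|_p\le2\|f-a\|_p$. The $p$-th powers of the gradients of $(f-a)_+$ and $(f-a)_-$ add up to at most that of $f$. So one of these two functions, call it $f_0$, is nonzero and satisfies
$$|A|\,\|\nabla f_0\|_{p,A}^p\le2^pC_0\|f_0\|_p^p,\qquad|\{f_0>0\}|\le\tfrac12|A|.$$

We use Maz'ya's dyadic truncation. For $j\in\mathbb Z$ put $\chi_j=\min\{1,(2^{-j}f_0-1)_+\}$. On every edge, $\sum_j2^j\nabla\chi_j=\nabla f_0$. Also $\{\chi_j>0\}=\{f_0>2^j\}$ and $\{\chi_j=1\}=\{f_0\ge2^{j+1}\}$. Therefore
$$\sum_j2^{jp}\Bigl(|A|\,\|\nabla\chi_j\|_{p,A}^p+|\{\chi_j>0\}|\Bigr)\le(2^pC_0+2)\|f_0\|_p^p\le C_2\sum_j2^{jp}|\{\chi_j=1\}|.$$
The sums are finite and positive. So some $\chi_j$ with $\{\chi_j=1\}\ne\emptyset$ satisfies (10).

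Now put $B_0=B$. Given $B_i$, choose $\phi_i$ on $B_i$ as in (10) and put $B_{i+1}=B_i\setminus\{\phi_i=1\}$. Stop at the first index $I$ for which $U=\bigcup_{i\le I}\{\phi_i>0\}$ has at least $|B|/4$ points. Up to that index $|B_i|>\frac34|B|$, so $|B_i|\ge2$ and the construction makes sense. It stops because each step removes a point.

We have $|U|\le\frac14|B|+\frac12|B|$. The disjoint union $T=\bigcup_{i\le I}\{\phi_i=1\}$ satisfies $|T|\ge|U|/C_2\ge|B|/(4C_2)$. Define
$$g(x)=\max\{\phi_i(x):i\le I,\ x\in B_i\}.$$
Then $g=1$ on $T$ and $g=0$ outside $U$.

Let $xy$ be an edge in $B$ with $g(x)>g(y)$. Then $y\notin T$, so $y$ lies in every $B_i$. Choosing $i$ with $g(x)=\phi_i(x)$, we get $g(x)-g(y)\le\phi_i(x)-\phi_i(y)$. Hence
$$\|\nabla g\|_{p,B}^p\le\sum_{i\le I}\|\nabla\phi_i\|_{p,B_i}^p\le\frac{C_2|T|}{\frac34|B|}\le2C_2 .$$
Take $\kappa=1/(4C_2)$ and $C_1=(2C_2)^{1/p}$. ∎

*Proof of Theorem 6.1.* Let $\Delta$ be the maximal degree of $X$.

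Suppose $(*_p)$ fails, and take sets $A$ with $|A|\,h^p(A)^p\to\infty$. Since $h^p(A)\le2\Delta^{1/p}$, we have $|A|\to\infty$. By (3), the uniform measure $\mu$ on $A$ satisfies
$$D_\mu(u)\le\frac{2\|\nabla u\|_p}{|A|^{1/p}h^p(A)} .$$
So $X$ is $p$-concentrated.

Conversely, suppose that $(*_p)$ holds and that $X$ is $p$-concentrated. With $\kappa$ and $C_1$ from Lemma 6.2, put
$$b=\frac{\kappa}{4(\Delta+1)},\qquad\theta=\frac b2,\qquad K=\frac{2C_1}\theta .$$
Let $\varepsilon>0$ be sufficiently small in terms of these constants. Choose $\mu$ as in the definition of concentration, with $\varepsilon/2$ in place of $\varepsilon$.

*Step 1: reduction to a finite graph.* There is a finite set $\Omega\supset\operatorname{supp}\mu$ such that
$$D_\mu(u)\le\varepsilon\|\nabla u\|_{p,\Omega}\quad\text{for all }u:\Omega\to\mathbb R. \tag{11}$$
Otherwise, on the balls $\Omega_n=B(o,n)$ with $n$ large, there would be functions $u_n$ with $u_n(o)=0$, $\|\nabla u_n\|_{p,\Omega_n}=1$ and $D_\mu(u_n)>\varepsilon$. Since $|u_n(x)|\le|x-o|$, a subsequence would converge pointwise. Its limit $u$ would satisfy $\|\nabla u\|_p\le1$ and $D_\mu(u)\ge\varepsilon$, contrary to the choice of $\mu$.

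*Step 2: an extremal cutoff.* Among the functions $\psi:\Omega\to[0,\infty)$ with
$$\int\psi\,d\mu\ge1,\qquad\|\nabla\psi\|_{p,\Omega}\le K, \tag{12}$$
choose one minimising $\sum_\Omega\psi$. The constant $1$ satisfies (12), so a minimiser exists by compactness. Let $A=\{\psi>0\}$, and let $B$ consist of $A$ and its neighbours in $\Omega$. By (3), (11) and (12),
$$\mu\{\psi<\tfrac12\}\le2\varepsilon K. \tag{13}$$
For small $\varepsilon$ this gives $\mu(A)\ge1/2$, and hence $|B|\ge1/(2\varepsilon)\geq 2$.

Take $g$ on $B$ from Lemma 6.2. Let $\tilde g=\min\{g,2\psi\}$ on $B$ and $\tilde g=0$ on $\Omega\setminus B$. This function vanishes outside $A$, and every edge of $\Omega$ with an end in $A$ lies in $B$. So $\|\nabla\tilde g\|_{p,\Omega}\le C_1+2K$.

Put $c=\int\tilde g\,d\mu\in[0,1]$ and $w=|g-c|$ on $B$. Then $0\le w\le1$ and $\|\nabla w\|_{p,B}\le C_1$. Since $\tilde g=g$ where $\psi\ge1/2$, the estimates (3), (11) and (13) give $\int_Aw\,d\mu\le\varepsilon(C_1+4K)$. Thus, for small $\varepsilon$,
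$$\int_A(b-w)\,d\mu\ge b(1-2\varepsilon K)-\varepsilon(C_1+4K)\ge\theta. \tag{14}$$

On the other hand, $\sum_Bw\ge\kappa|B|\,c+\kappa|B|(1-c)=\kappa|B|$. Compare each point of $B\setminus A$ with one of its neighbours in $A$, and apply Hölder's inequality. This gives
$$\sum_Bw\le(\Delta+1)\sum_Aw+C_1|B|^{1-1/p}.$$
For small $\varepsilon$ the last term is at most $\kappa|B|/2$. Hence
$$\sum_Aw\ge2b|B|. \tag{15}$$

*Step 3: a better cutoff.* Let $\xi=b-w$ on $B$ and $\xi=0$ on $\Omega\setminus B$. For small $\tau>0$ put
$$\psi_\tau=\bigl((1-\tau\theta)\psi+\tau\xi\bigr)_+ .$$
Since $A$ is finite, the expression in brackets is positive on $A$ for small $\tau$. By (14),
$$\int\psi_\tau\,d\mu\ge(1-\tau\theta)+\tau\theta=1 .$$

Taking the positive part does not increase gradients. On an edge of $\Omega$ not contained in $B$, the function $\psi$ vanishes at both ends. Therefore, as $\tau\to0$,
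$$\|\nabla\psi_\tau\|_{p,\Omega}^p\le\bigl((1-\tau\theta)K+\tau C_1\bigr)^p+O(\tau^p)=(K-\tau C_1)^p+O(\tau^p).$$
Because $p>1$, this is at most $K^p$ for small $\tau$. So $\psi_\tau$ satisfies (12). But (15) gives
$$\sum_\Omega\psi_\tau\le\sum_\Omega\psi+\tau\Bigl(b|B|-\sum_Aw\Bigr)<\sum_\Omega\psi,$$
contradicting minimality. ∎

*Proof of Theorem B.* Apply Theorem 4.1, and apply Proposition 5.3 to the identity map. For $p\ge1$, they show that $\operatorname{Con}Z$ is $p$-concentrated exactly when $p\le\operatorname{Confdim}Z$. Theorem 6.1 then gives the stated equivalence for $p>1$.

To compute $p_\Lambda$ it remains to consider $p=1$. Comparing norms gives $|A|^{1/p}h^p(A)\le|A|\,h^1(A)$, so $(*_1)$ implies $(*_p)$ for all $p>1$. Hence the value $p=1$ does not affect the infimum, and $p_\Lambda(\operatorname{Con}Z)=\max\{1,\operatorname{Confdim}Z\}$. The same argument applies to any graph quasi-isometric to $\operatorname{Con}Z$, and so to non-elementary hyperbolic groups. ∎
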